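# Orientations for counting real curves on K3 and abelian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bryan–Leung formulas count complex curves of every genus on K3 and abelian surfaces. On real K3 surfaces, a counterpart is known in genus zero. We construct signed counts of real curves of every even genus, on real K3 surfaces with a spherical component and on real abelian surfaces, and evaluate them in closed form. The curves counted are the dividing curves with connected real part. For these, only one of the two types of hyperbolic wall occurs, and its contributions cancel. The elliptic walls then determine the count. On K3 surfaces this gives lower bounds whose logarithm is asymptotically half that of the complex count. On abelian surfaces it gives invariants of unbounded genus refined by Mikhalkin's quantum index.

## 1. Introduction

Let $X$ be a K3 or abelian surface with a real structure $\phi$. Bryan and Leung [BL1, BL2] counted the complex curves of genus $g$ in a primitive class through $g$ general points of $X$. Kharlamov and Răsdeaconu [KR1, KR2] found the real counterpart for rational curves on K3 surfaces, using Welschinger's signs [W1]. We know of no real counterpart in arbitrary genus, and of no lower bound in arbitrary genus that holds for all general configurations of points. This paper supplies both in every even genus.

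The difficulty with positive genus is not special to these surfaces. Welschinger's count already fails to be invariant for plane elliptic curves [IKS]. Shustin's invariants of genus $g$ [Sh] require a del Pezzo surface with at least $g+1$ real components. Mikhalkin's refinement by the quantum index [Mi] concerns rational curves, and its extensions to toric surfaces by Itenberg and Shustin [IS1, IS2] reach genus two.

Our method comes from Parker's orientation comparisons for bordered curves in dimension six [P]. A family of bordered curves ends when a boundary circle shrinks to an *elliptic* node, or when the boundary acquires a *hyperbolic* node. Parker separates two hyperbolic cases:

1. At a *disconnected* crossing, the two branches lie on different boundary circles of the normalisation, and smoothing merges these circles.
2. At a *connected* crossing, they lie on the same circle, and smoothing splits it.

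He compares orientations at each wall by deforming an abstract linear problem, and finds that the two hyperbolic cases behave differently.

We use this distinction in dimension four. If the curves being counted have connected boundary, a connected crossing never occurs, whatever the genus. The disconnected crossings contribute the intersection number of two circles in the Lagrangian, which vanishes. Only elliptic walls remain, and each contributes a Bryan–Leung number.

For discs, several of these ingredients are known. Cancellation through the intersection number of two boundary circles appears in Welschinger's work [W2]. Wall-crossing at elliptic nodes is due to Fukaya [F]. Lin [Lin] combined it with hyperkähler families to relate discs on a special Lagrangian sphere in a K3 surface to closed rational curves. What is new here is the extension to all genera, the case of abelian surfaces, and the consequences for real curves.

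We do not treat odd genus, real point constraints or toric surfaces. We also exclude certain classes, specified below.

Section 2 constructs a family of real surfaces and studies the curves in it. Section 3 defines orientations and compares them at the two walls. Section 4 proves the formula, and Section 5 evaluates it.

### 1.1. Wall and chamber structure

We identify $H_2(X)$ with $H^2(X)$. Choose a holomorphic two-form $\Omega=\rho+i\eta$ with $\phi^*\Omega=\bar\Omega$. Let $L$ be a component of the real locus, oriented by $\rho$. The *real Néron–Severi group* consists of the integral classes $x$ with $\phi_*x=-x$ and $\eta(x)=0$. We work in one of two settings.

**(K)** $X$ is a K3 surface, $L$ is a sphere, and the real Néron–Severi group is generated by an ample class $\beta$. Set $s_L=\rho(L)/2$.

**(A)** $X=\mathbb C^2/(\Lambda\oplus2\pi i\mathbb Z^2)$ for a lattice $\Lambda\subset\mathbb R^2$, the involution $\phi$ is complex conjugation, and $L=\mathbb R^2/\Lambda$. The real Néron–Severi group is generated by an ample class $B$. Set $\beta=2B$ and $s_L=\infty$.

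The condition on the Néron–Severi group holds for very general polarised surfaces of each kind. In both settings $H_1(L)\to H_1(X)$ is injective, so
$$H_2(X,L)=H_2(X)/\mathbb Z[L].$$

A real curve is *dividing* if the real part of its normalisation separates the normalisation into two halves. If that real part is connected, each half $\Sigma$ has genus $h$ and one boundary circle, and the curve has genus $2h$. A half with boundary on $L$ has a class $\alpha\in H_2(X,L)$, and the curve then has class $\alpha-\phi_*\alpha$.

**Definition 1.1.** A class $\alpha$ with $\alpha-\phi_*\alpha=\beta$ is *admissible* if $\rho(c)\ne0$ for every lift $c\in H_2(X)$ of $\alpha$, and moreover:

- in setting (A), $\alpha\cdot L\neq0$;
- in setting (K), $\bar\rho(\alpha)\ne0$, where $\bar\rho=\rho+s_L[L]$. (Note that $\bar\rho(L)=0$.)

On a very general surface, this excludes at most one class.

Let $DG_2=\sum_{n\ge1}n\sigma_1(n)x^n$ and $\Delta=x\prod_{n\geq1}(1-x^n)^{24}$. The Bryan–Leung numbers $N_h(n)$ are defined by
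$$\sum_nN_h(n)x^n=\begin{cases}(DG_2)^h/\Delta&\text{in setting (K)},\\ h\,(DG_2)^{h-1}&\text{in setting (A)}.\end{cases}$$

**Theorem 1.2 (Real Bryan–Leung formula).** *Let $h\ge1$, let $\alpha$ be admissible, and let $p_1,\dots,p_h\in X$ be general points. There are finitely many holomorphic curves of genus $h$ and class $\alpha$, with connected boundary on $L$, passing through these points. With the signs of Section 3, their number is*
$$W_h(\alpha)=\sum_c|c\cdot L|\;N_h(c^2/2). \tag{1.1}$$
*The sum is over the lifts $c$ of $\alpha$ for which $s\mapsto\rho(c)+s\,(c\cdot L)$ changes sign on $(0,s_L)$. In particular, the count is independent of the points.*

Every term of (1.1) is nonnegative. A half of a real curve through general pairs $p_j,\bar p_j$ contains exactly one point of each pair. So the number of real curves of class $\beta$ and genus $2h$ through $h$ general conjugate pairs is at least
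$$2^{h-1}\sum_{\alpha\text{ admissible}}W_h(\alpha). \tag{1.2}$$

The following table summarises the proof.

| | Elliptic | Disconnected hyperbolic | Connected hyperbolic |
|---|---|---|---|
| Normalisation | closed curve of class $c$ | two boundary circles $\gamma_1,\gamma_2$ | does not occur |
| Sign at the node | local intersection with $L$ | local intersection of $\gamma_1$ and $\gamma_2$ | — |
| Sum over the nodes | $c\cdot L$ | $\gamma_1\cdot\gamma_2=0$ | — |
| Comparison | Lemma 3.2 | Lemma 3.1 | — |

## 2. Hyperkähler families

In this section, we deform $X$ through real surfaces in which $L$ shrinks. We show that curves of class $\alpha$ cannot break in this family, and that curves through general points are regular.

### 2.1. The family

Let $\omega$ be the Ricci-flat Kähler form whose class is a multiple of $\beta$, scaled so that $\omega^2=\rho^2=\eta^2$. By uniqueness, $\phi^*\omega=-\omega$. Consider the complex structure $I$ with Kähler form $\rho$ and holomorphic form $\eta+i\omega$. The involution $\phi$ is $I$-holomorphic, so $L$ is a smooth $I$-complex curve.

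The class
$$r_s=[\rho]+s[L]$$
is $I$-Kähler for $0\le s<s_L$. Indeed, $r_s^2>0$ and $r_s(L)>0$ in this range, and $L$ meets every other irreducible $I$-curve nonnegatively. On K3 surfaces and tori these conditions suffice; see [Hu, Chapter 8] for the K3 case.

Yau's theorem gives a smooth family of $\phi$-invariant $I$-Kähler forms $\rho^s$, with $\rho^0=\rho$, $(\rho^s)^2=\omega^2$ and $[\rho^s]=\lambda_sr_s$ for some $\lambda_s>0$. For $|\theta|<\pi/2$, let $J^{s,\theta}$ be the complex structure with Kähler form and holomorphic form
$$\omega_\theta=\cos\theta\,\omega+\sin\theta\,\eta,\qquad \Omega^{s,\theta}=\rho^s+i(\cos\theta\,\eta-\sin\theta\,\omega).$$
The surface $L$ is special Lagrangian for each of these structures, so its Maslov class vanishes.

Write $X_s=(X,J^{s,0})$. This is a real projective surface, and its real Néron–Severi group does not depend on $s$.

Fix an admissible class $\alpha$. Call $s$ a *wall* if $r_s(c)=0$ for some lift $c$ of $\alpha$. By admissibility, $0$ is not a wall, and $c\cdot L\ne0$ at every wall. Each compact subinterval of $[0,s_L)$ contains finitely many walls, because $r_s(L)>0$.

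### 2.2. Minimal area

**Lemma 2.1.** *Let $u$ be a stable $J^{s,\theta}$-holomorphic map of class $\alpha$ with boundary on $L$. Then $\theta=0$, and $u$ has exactly one nonconstant component. If this component is closed, it is birational onto its image and $s$ is a wall. If it is bordered, its double is birational onto its image.*

*Proof.* We have $\eta(\alpha)=\frac12\eta(\beta)=0$ and $\omega(\alpha)>0$. Since $\operatorname{Im}\Omega^{s,\theta}$ vanishes on $u$, it follows that $\theta=0$.

Let $Z$ be any relative two-cycle carried by holomorphic curves in $X_s$. Then $Z-\phi_*Z$ lies in the real Néron–Severi group, so in setting (K) it is a multiple of $\beta$.

In setting (A), $H_2(X)$ is the direct sum of its invariant and anti-invariant parts, and $Z$ lifts to $H_2(X)$. So $Z-\phi_*Z$ is twice an anti-invariant class, and is again a multiple of $\beta$.

In both settings, therefore,
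$$\omega(Z)\in\mathbb Z\,\omega(\alpha). \tag{2.1}$$
Hence there is exactly one nonconstant component. If it is closed, (2.1) shows that it is not a multiple cover, and its class $c$ satisfies $r_s(c)=0$.

If it is bordered, its double has class $\beta$. In setting (K), $\beta$ is primitive, so the double is birational.

In setting (A), the only other possibility is a double cover of a real curve $C_0$ of class $B$. Let $\nu$ count the preimages, in the bordered component, of a general point of $C_0$. Then $\nu$ jumps only along $L$, and $\nu+\nu\circ\phi=2$. The region $\{\nu=2\}$ is a relative cycle of area at most $\omega(B)/2=\omega(\alpha)/2$, so it is empty by (2.1). Thus $\nu=1$ and $\alpha$ is the image of $B$. This gives $\alpha\cdot L=0$, contradicting admissibility. ∎

### 2.3. Curves through general points

**Lemma 2.2.** *Let $Y$ be a projective K3 or abelian surface, and fix a curve class and an integer $g\ge1$. An integral curve of this class through $g$ general points has geometric genus at least $g$. There are finitely many of genus exactly $g$. Each of these is smooth at the given points, its normalisation $C$ is immersed, and*
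$$H^0\big(C,K_C(-x_1-\dots-x_g)\big)=0,$$
*where the $x_j$ are the preimages of the points.*

*Proof.* Consider a general member of a family of birational maps from smooth curves, and let $R$ be its ramification divisor. Since $K_Y$ is trivial, the tangent space of the family injects into $H^0(C,K_C(-R))$; see [AC, DS]. So curves of genus $g'$ move in dimension at most $g'$.

If a family of genus $g$ has dimension $g$, then $R=0$, because $K_C$ has no base points. Its tangent space is then all of $H^0(K_C)$. The remaining claims follow from generic smoothness of the evaluation map. ∎

The configurations $(p_1,\bar p_1,\dots,p_h,\bar p_h)$ are Zariski dense in $X_s^{2h}$. We call $p_1,\dots,p_h$ *general* for $X_s$ if the points are not real and this configuration satisfies Lemma 2.2 for the class $\beta$.

For any map $u$, the form $u^*\Omega^{s,\theta}$ is bilinear in $\partial u$ and $\bar\partial u$. Linearising at a holomorphic map gives
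$$\delta\!\int u^*\Omega^{s,\theta}=\kappa\int\Omega^{s,\theta}\big(du\wedge\delta(\bar\partial u)\big) \tag{2.2}$$
for a universal constant $\kappa\neq0$. Here the variation includes the parameters $s$ and $\theta$.

**Lemma 2.3.** *Suppose that $s$ is not a wall and that the points are general for $X_s$. Consider stable maps of class $\alpha$ through the points, whose smoothed domain has genus $h$ and connected boundary. There are finitely many. Each is an immersion of a smooth domain, and is regular when $\theta$ is allowed to vary.*

*Proof.* By Lemma 2.1, the double of the nonconstant component is an integral curve of genus at most $2h$ through $2h$ general points. By Lemma 2.2, its genus is $2h$. So the domain is smooth and the map is an immersion.

With $\theta$ varying and the point constraints imposed, the linearised problem has index $(2h-1)+1-2h=0$. The integral of $\operatorname{Im}\Omega^{s,\theta}$ over $\alpha$ is $-\sin\theta\,\omega(\alpha)$. So (2.2) shows that $\delta\theta=0$ for any element of the kernel. The kernel is therefore the real part of $H^0\big(K_C(-\sum(x_j+\bar x_j))\big)$, which vanishes. ∎

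**Lemma 2.4.** *Let $s$ be a wall with $r_s(c)=0$, and let $p_1,\dots,p_h$ satisfy Lemma 2.2 for the class $c$ on $X_s$. There are $N_h(c^2/2)$ closed stable maps of genus $h$ and class $c$ through the points. Each is regular in the two-parameter family $J^{s,\theta}$. They all have the same sign, equal to a universal sign times $\operatorname{sgn}(c\cdot L)$.*

*Proof.* By (2.1), the class $c$ is primitive and every curve in it is integral. By Lemma 2.2, the stable maps are immersions $v$ of smooth curves. At fixed $(s,\theta)$, the constrained linearisation is complex-linear and injective. Its cokernel is
$$H^1\big(K_C(-\textstyle\sum x_j)\big)\cong H^1(K_C)\cong\mathbb C.$$

Each map therefore contributes $1$ to the reduced Gromov–Witten invariant. For primitive classes, this invariant is $N_h(c^2/2)$ by [BL1, BL2]. (When $h=1$ in setting (A), this says that exactly one translate of an elliptic subgroup passes through a given point.)

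By (2.2), the map from the parameter plane to the cokernel is a nonzero complex multiple of the derivative of $\Omega^{s,\theta}(c)$. That derivative is
$$\partial_s\mapsto\lambda_s\,(c\cdot L),\qquad\partial_\theta\mapsto-i\,\omega(c).$$
It is an isomorphism, and its sign is $-\operatorname{sgn}(c\cdot L)$. ∎

## 3. Orientations

In this section, we orient the deformation problem of a curve with connected boundary, and compare orientations at the two walls. We use the exact triples of [P, Sections 3–4], whose construction does not depend on the rank of the bundle. The comparisons in [P] are for rank three, so we prove the rank-two statements that we need.

### 3.1. Curves with connected boundary

Fix a Spin structure on $L$, translation-invariant in setting (A). For $u\colon(\Sigma,\partial\Sigma)\to(X,L)$, write $(E,F)=u^*(TX,TL)$.

The deformation complex $D_u$ is the cone of the map $du$, from the $\bar\partial$ operator on vector fields to the Cauchy–Riemann operator on $(E,F)$. Scaling this *coupling* map to zero identifies $\det D_u$ with the determinant line of the uncoupled problem.

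We include in $D_u$ the interior marked points, their point constraints, and any parameters. The first two contribute complex factors, and the parameters contribute a fixed oriented vector space.

Suppose that $\partial\Sigma$ is connected. We orient $\det D_u$ as follows.

1. Trivialise $F$ compatibly with the Spin structure, and make the uncoupled operator standard near $\partial\Sigma$.
2. Stretch the neck along $\partial\Sigma$ until it becomes an elliptic node $q$. Let $\Sigma_c$ be the resulting closed surface, marked at $q$.
3. Use the exact triple
$$0\to D_{\rm node}\to D_{\Sigma_c}\to(\mathbb R\to JF_q)\to0, \tag{3.1}$$
in which $\mathbb R$ is the smoothing direction. Give $\det D_{\Sigma_c}$ its complex orientation, and orient $JF_q$ by the orientation of $L$.
4. Transport the resulting orientation back to $\det D_u$.

The result depends only on the Spin class of the trivialisation. This follows by adding a trivial rank-one summand and applying [FOOO, Chapter 8] or [P, Section 4.3]. The orientation is continuous in families, and extends by continuity to curves with a boundary node.

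The quotient in (3.1) has odd index. With several boundary circles, the orientation would therefore depend on their ordering. Connected boundary removes this choice.

A regular isolated curve has acyclic deformation complex, so its determinant line is canonically $\mathbb R$. Comparing with our orientation defines the sign of the curve. This definition involves one overall sign convention for each $h$, which we fix in Section 4.3.

### 3.2. Disconnected hyperbolic crossing

**Lemma 3.1.** *Let $v$ be a regular isolated curve in the two-parameter family, with connected domain and two boundary circles $\gamma_1,\gamma_2$. There is a sign $\varepsilon(v)$ with the following property. For every transverse crossing $y$ of $\gamma_1$ with $\gamma_2$, the family obtained by smoothing $y$ has boundary orientation $\varepsilon(v)\operatorname{sgn}(y)$. Here $\operatorname{sgn}(y)$ is the local intersection number in $L$.*

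*Proof.* We place all the crossings in one connected family of abstract wall problems.

Choose trivialisations $\tau_i$ of $F$ over $\gamma_i$, compatible with the Spin structure, and set the coupling to zero. For any $(x_1,x_2)\in\gamma_1\times\gamma_2$, identify the fibres at $x_1$ and $x_2$ using $\tau_1$ and $\tau_2$. This defines a nodal problem $D_{\rm node}$, whether or not $v(x_1)=v(x_2)$.

Let $D_{\rm wall}$ be the complex of deformations preserving the node. There are exact triples
$$0\to D_{\rm wall}\to D_v\to\operatorname{Cone}(K)\to0,\qquad 0\to D_{\rm node}\to D_{\rm wall}\to\mathbb R\to0.$$
Here $K\colon T_{x_1}\gamma_1\oplus T_{x_2}\gamma_2\to F_{x_1}$ is the incidence map, which is zero while the coupling is zero. The line $\mathbb R$ is the smoothing direction.

The first triple orients $\det D_{\rm wall}$, using a fixed orientation of $\det D_v$, the boundary orientations of the $\gamma_i$, and the orientation of $L$. The second triple also orients $\det D_{\rm wall}$, using the outward smoothing direction and the orientation of Section 3.1 for the glued trivialisation. Both orientations are continuous in $(x_1,x_2)$. Since $\gamma_1\times\gamma_2$ is connected, their ratio is constant.

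Now let $(x_1,x_2)$ be an actual crossing $y$. Move $\tau_2$ through a path of constant matrices in $GL^+(2,\mathbb R)$ until it agrees with $\tau_1$ at $y$, and then restore the coupling. The ratio is unchanged along this path. The glued trivialisation is compatible with the Spin structure, because it is compatible on each of the two loops. So the second orientation is now the geometric boundary orientation.

The complex $D_v$ is acyclic, and $K$ is the isomorphism
$$(w_1,w_2)\mapsto dv(w_1)-dv(w_2).$$
Thus the first orientation is $\operatorname{sgn}\det K$ times a sign depending only on $v$. Finally, $\operatorname{sgn}\det K=-\operatorname{sgn}(y)$. ∎

### 3.3. Elliptic wall

**Lemma 3.2.** *Let $v$ be a regular isolated closed curve in the two-parameter family, with sign $\varepsilon(v)$. Suppose that $v$ meets $L$ transversely at $q$, with local intersection number $\operatorname{sgn}(q)$. The family obtained by opening a boundary circle at $q$ has boundary orientation $\pm\varepsilon(v)\operatorname{sgn}(q)$, where $\pm$ is universal.*

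*Proof.* A constant frame over a small boundary circle is compatible with the Spin structure. So the orientation near this end of the family is given directly by (3.1).

Removing the smoothing direction from (3.1) leaves the triple
$$0\to D_{\rm wall}\to D_{\Sigma_c}\to JF_q\to0.$$
Up to a universal sign, the boundary orientation is the one that this triple induces on $\det D_{\rm wall}$.

Since $v$ is regular and isolated, $D_{\Sigma_c}$ is quasi-isomorphic to $T_q\Sigma_c$, which records the motion of the marked point. Its orientation is $\varepsilon(v)$ times the complex orientation. So $D_{\rm wall}$ is quasi-isomorphic to the map
$$T_q\Sigma_c\to T_{v(q)}X/T_{v(q)}L.$$
The sign of this map is $\operatorname{sgn}(q)$, again up to a universal sign. ∎

## 4. The wall-crossing formula

We first show that there are no curves when $s$ is close to $s_L$. We then compare with $s=0$ by a cobordism.

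### 4.1. The empty chamber

In setting (A), write the coordinates on $\mathbb C^2$ as $w_j=u_j+i\vartheta_j$, and take $\Omega=dw_1\wedge dw_2$. Then
$$\rho=du_1\wedge du_2-d\vartheta_1\wedge d\vartheta_2.$$
Let $T$ be the imaginary subtorus, oriented by $\rho$. We have $L\cdot T=1$, $L^2=T^2=0$ and $\rho(T)=4\pi^2$, and $B$ is orthogonal to $L$ and $T$. Put
$$V=\rho(L),\qquad m=B^2/2,\qquad k=\alpha\cdot L.$$
The lifts of $\alpha$ are the classes $B+kT+nL$ with $n\in\mathbb Z$.

**Lemma 4.1.** *Suppose that $s$ is not a wall and is sufficiently close to $s_L$. Then there are no curves as in Lemma 2.3.*

*Proof in setting (A).* Integrating constant two-forms over such a curve gives a real class $\xi=B+kT+tL$. It is a limit of positive combinations of complex lines in a two-dimensional complex vector space. Hence $\xi^2\ge0$ and $r_s(\xi)=0$.

The second condition gives $t=-k(4\pi^2+s)/V$. The first then reads
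$$m\ge k^2(4\pi^2+s)/V.$$
Since $k\ne0$, this fails for large $s$.

*Proof in setting (K).* We close up the curve by a chain in $L$, and bound the resulting class independently of $s$.

Let $u$ be such a curve, and put $p=\beta^2/2+1$. The double of $u$ is an immersed integral curve of arithmetic genus $p$. So $\gamma=u(\partial\Sigma)$ has at most $p$ self-crossings, and the interior of $\Sigma$ meets $L$ at most $p$ times, both counted with multiplicity.

Choose $y_0\in L$ off the curve, and identify $L\setminus\{y_0\}$ with $\mathbb R^2$. Let $\nu$ be the winding number function of $\gamma$. The circle $\gamma$ cuts $L$ into at most $p+2$ regions, so $|\nu|\le p+1$.

Regard $\nu$ as a two-chain in $L$. The cycle $\Sigma-\nu$ represents a lift $c$ of $\alpha$. The form $\rho^s$ vanishes on $\Sigma$ and is an area form on $L$, so
$$|r_s(c)|\le(p+1)\,r_s(L).$$

To bound $c\cdot L$, take a vector field $\zeta$ on $L$ that is constant on $\mathbb R^2$ and vanishes only at $y_0$. Push $L$ off itself along $J\zeta$. Since $\nu=0$ near $y_0$, the push-off meets only the part $\Sigma$ of our cycle.

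These intersections occur in two places. Those near the interior intersections of $\Sigma$ with $L$ contribute at most $p$ in absolute value. The others lie near the points where the tangent of $\gamma$ is a positive multiple of $\zeta$. Up to sign, they contribute the rotation number of $\gamma$, which is at most $p+1$ in absolute value by Whitney's formula. Thus $|c\cdot L|\le2p+1$.

Since $\bar\rho=r_s+\frac12r_s(L)\,[L]$, we obtain
$$|\bar\rho(\alpha)|\le(2p+2)\,r_s(L).$$
The right side tends to zero as $s\to s_L$, whereas $\bar\rho(\alpha)\ne0$. ∎

### 4.2. The cobordism

Only finitely many lifts $c$ in (1.1) have $N_h(c^2/2)\ne0$. In setting (K) this is because $L^2<0$. In setting (A) it follows from the computation in Section 5.1. Choose $S<s_L$ as in Lemma 4.1, and larger than the walls of all these lifts.

By Lemma 2.3, the count on $X_0$ is unchanged by a small motion of the points. So we may assume that they are also general for $X_S$, and satisfy the hypothesis of Lemma 2.4 at every wall in $[0,S]$. Fix a small $\theta_0>0$, and consider parameters in $[0,S]\times[-\theta_0,\theta_0]$.

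We use three standard facts about holomorphic curves with Lagrangian boundary.

- **Compactness.** Stable maps of fixed topological type and class form a compact space, over any compact family of tame almost complex structures [Liu].
- **Transversality.** For a generic family, somewhere injective maps from connected domains are regular. Their evaluation maps at distinct points are transverse to any given submanifold [MS, Chapter 3]. The proof uses an interior injective point and unique continuation, and applies equally with boundary.
- **Gluing.** Suppose that a stable map has no automorphisms, has a single node, and that this node is on the boundary. If the map is regular among maps with this node, then near it the moduli space is a manifold with boundary, and the smoothing parameter is a collar coordinate [Liu; FOOO, Chapters 7–8].

Make a small generic perturbation of $J^{s,\theta}$ through $\omega_\theta$-tame almost complex structures, leaving it unchanged near $s=0$ and $s=S$.

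Let $\mathcal M$ be the space of parameters together with stable maps of class $\alpha$ through $p_1,\dots,p_h$, whose smoothed domain has genus $h$ and connected boundary.

**Proposition 4.2.** *The space $\mathcal M$ is a compact oriented one-manifold with boundary. Its boundary consists of the curves on $X_0$ from Lemma 2.3, together with the following.*

- *(H) Pairs $(v,y)$, where $v$ is a regular isolated curve with connected domain and two boundary circles, and $y$ is a transverse crossing between the two circles.*
- *(E) Pairs $(v,q)$, where $v$ is a regular isolated closed curve of genus $h$ through the points, whose class lifts $\alpha$, and $q$ is a transverse intersection of $v$ with $L$.*

*If $v$ occurs in (H), then it occurs with every crossing between its two circles. Every pair described in (E) occurs.*

*Proof.* We show that each map has a single nonconstant component, and then count dimensions.

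If the perturbation is small enough, every map in $\mathcal M$ has $|\theta|<\theta_0$ and exactly one nonconstant component, and this component is somewhere injective. Otherwise, compactness would give a limit for the unperturbed family. Nonconstant components have area bounded below, so two of them would contradict Lemma 2.1. Also, the limit is embedded near a general point, and the rest of its domain maps away from the image of that point. Nearby maps are therefore injective there too.

The nonconstant component passes through all the $p_j$.

Suppose first that it is bordered, and that its double has genus $g'\le2h$. Such curves through the points move in dimension $g'+1-2h$. So $g'=2h$ or $g'=2h-1$. In the first case the domain is smooth, and we are at an interior point of $\mathcal M$ or at $s=0$. There are no curves at $s=S$, by Lemma 4.1.

In the second case, the doubled domain either has a single real node, or has a contracted tail of genus one attached at a real point. We consider the possibilities in turn.

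- An elliptic node would give the smoothed domain a second boundary circle, so it cannot occur.
- Cutting an oriented surface with connected boundary along a separating arc gives two surfaces with connected boundary. Their doubles have even genus, so the tail cannot occur.
- Cutting along a nonseparating arc gives a connected surface with two boundary circles. The node is then a disconnected crossing.

This gives (H). Conversely, smoothing any crossing between the two circles produces genus $h$ and connected boundary.

Suppose next that the nonconstant component is closed, of genus $h'\le h$. Such curves through the points move in dimension $2(h'-h)$, so $h'=h$. The rest of the domain is then a boundary circle collapsed to a point of $L$. This gives (E).

In both cases transversality makes the crossings and intersections transverse. Gluing then gives exactly one end of $\mathcal M$ for each pair. Section 3.1 provides the orientation. ∎

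### 4.3. Proof of Theorem 1.2

Finiteness is Lemma 2.3. The signed count of boundary points of $\mathcal M$ is zero, and we evaluate its three parts.

The boundary at $s=0$ contributes $W_h(\alpha)$, up to an overall sign.

Consider a curve $v$ in (H). Since $H_1(L)\to H_1(X)$ is injective, we have $[\gamma_1]+[\gamma_2]=0$ in $H_1(L)$. By Lemma 3.1, the total contribution of $v$ is
$$\varepsilon(v)\,\gamma_1\cdot\gamma_2=-\varepsilon(v)\,\gamma_1\cdot\gamma_1=0.$$

By Lemma 3.2, a closed curve $v$ of class $c$ in (E) contributes $\pm\varepsilon(v)\,(c\cdot L)$. In the unperturbed family, closed curves of class $c$ occur only where $\theta=0$ and $r_s(c)=0$. There they are described by Lemma 2.4. They are regular, so by compactness a small perturbation preserves their number and their signs.

A lift $c$ with a wall in $(0,S)$ therefore contributes, up to a universal sign,
$$\operatorname{sgn}(c\cdot L)\,(c\cdot L)\,N_h(c^2/2)=|c\cdot L|\,N_h(c^2/2).$$
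By the choice of $S$, these lifts include all nonzero terms of (1.1). So (1.1) holds up to a sign that is independent of $X$, $\alpha$ and the points. We fix the convention left open in Section 3.1 so that this sign is positive. ∎

## 5. Evaluating the formula

### 5.1. Abelian surfaces and the quantum index

We use the notation of Section 4.1. Write $z_j=e^{w_j}$, so that $X$ is a quotient of $(\mathbb C^*)^2$. Since $\rho$ vanishes on holomorphic curves, a half $\Sigma$ satisfies
$$k=\alpha\cdot L=-\frac1{4\pi^2}\int_\Sigma d\log|z_1|\wedge d\log|z_2|.$$
Thus $-4k$ is the quantum index of [Mi]. The class $\alpha$ is determined by $k$, and we write $W_{h,k}$ for its count.

**Corollary 5.1.** *Suppose that $V/\pi^2$ is irrational. For $h\geq1$ and $k\ne0$,*
$$W_{h,k}=|k|\sum_{j>4\pi^2|k|/V}N_h(m-|k|j).$$
*If $V>4\pi^2m$, then $\sum_{k\ne0}W_{h,k}\,q^k$ is the coefficient of $x^m$ in*
$$h\,(DG_2)^{h-1}\sum_{k,j\ge1}k\,(q^k+q^{-k})\,x^{kj}.$$

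*Proof.* For $c=B+kT+nL$, we have
$$c\cdot L=k,\qquad c^2/2=m+kn,\qquad\rho(c)=4\pi^2k+nV.$$
So $\alpha$ is admissible. The lift $c$ appears in (1.1) exactly when $\rho(c)$ and $k$ have opposite signs. This means that $n=-j\operatorname{sgn}k$ with $j>4\pi^2|k|/V$.

Nonzero terms have $|k|\le m$. If $V>4\pi^2m$, the condition on $j$ is therefore $j\ge1$. ∎

For example, take $m=4$, $h=2$ and $V>16\pi^2$. The refined count is
$$38(q+q^{-1})+24(q^2+q^{-2})+6(q^3+q^{-3}).$$
By (1.2), at least $272$ real curves of genus four pass through any two general conjugate pairs.

**Remark 5.2 (A check in genus two).** For $h=1$, Corollary 5.1 gives $W_{1,k}=|k|$ when $k$ divides $m$ and $4\pi^2k^2<mV$, and zero otherwise. Both conditions can be seen directly. The exterior product of two generators of $H_1(\Sigma)$ is a lift $c$ with $c^2=0$, which forces $k$ to divide $m$. The inequality is the positivity condition from Lemma 4.1. The factor $|k|$ is the absolute value of the signed number of real translates of $\Sigma$ through $p_1$.

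### 5.2. K3 surfaces

In setting (K), the sum (1.1) runs over the lifts $c$ for which $\rho(c)$ and $\bar\rho(c)$ have opposite signs. The formula depends on the period $\rho$, and jumps when $\rho(c)$ passes through zero. The resulting lower bounds nevertheless grow at a uniform rate.

Curves of our type can exist only if $\beta\in(1-\phi_*)H_2(X)$. This condition is automatic when the real locus is a single sphere. In that case Smith theory shows that $H_2(X)$ is a free module over the group ring of $\mathbb Z/2$.

**Corollary 5.3.** *Fix $h\ge1$, the K3 lattice with its involution, the class $[L]$, and a class $\rho$ that vanishes on no nonzero invariant integral class. Consider surfaces as in (K) with these data and with $\beta\in(1-\phi_*)H_2(X)$. As $\beta^2\to\infty$, the number of real curves of class $\beta$ and genus $2h$ through any $h$ general conjugate pairs is at least*
$$\exp\Big((2\pi+o(1))\sqrt{\beta^2/2}\Big).$$
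*The corresponding number of complex curves is $\exp\big((4\pi+o(1))\sqrt{\beta^2/2}\big)$.*

*Proof.* Let $H^+$ be the invariant lattice. The classes $c$ with $c-\phi_*c=\beta$ are the classes $(\beta+v)/2$, where $v$ runs over one coset of $2H^+$ in $H^+$.

The functionals $\rho$ and $\bar\rho$ are linearly independent on $H^+$, so the cone $\{\rho>0>\bar\rho\}$ is open and nonempty. For each of the finitely many cosets of $2H^+$, fix a representative $v$ in this cone.

For the relevant coset, put $c=(\beta+v)/2$. Then $\rho(c)>0>\bar\rho(c)$, and in particular $c\cdot L\ne0$. The class of $c$ in $H_2(X,L)$ is admissible. Indeed, a lift on which $\rho$ vanished would equal $\beta/2$, whereas $\beta$ is primitive. So (1.1) and (1.2) give at least $N_h(c^2/2)$ real curves, where
$$c^2/2=\beta^2/8+O(1).$$

The coefficients of $1/\Delta$ satisfy the Hardy–Ramanujan estimate, and those of $DG_2$ are positive and grow polynomially. Hence $\log N_g(n)\sim4\pi\sqrt n$ for each fixed $g$, which gives both estimates. ∎

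## References

[AC] E. Arbarello and M. Cornalba, Footnotes to a paper of Beniamino Segre, *Math. Ann.* 256 (1981).

[BL1] J. Bryan and N. C. Leung, The enumerative geometry of K3 surfaces and modular forms, *J. Amer. Math. Soc.* 13 (2000).

[BL2] J. Bryan and N. C. Leung, Generating functions for the number of curves on abelian surfaces, *Duke Math. J.* 99 (1999).

[DS] T. Dedieu and E. Sernesi, Equigeneric and equisingular families of curves on surfaces, *Publ. Mat.* 61 (2017).

[F] K. Fukaya, Counting pseudo-holomorphic discs in Calabi–Yau 3-fold, *Tohoku Math. J.* 63 (2011).

[FOOO] K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, *Lagrangian Intersection Floer Theory: Anomaly and Obstruction*, AMS/IP, 2009.

[Hu] D. Huybrechts, *Lectures on K3 Surfaces*, Cambridge University Press, 2016.

[IKS] I. Itenberg, V. Kharlamov and E. Shustin, Welschinger invariant and enumeration of real plane rational curves, arXiv:math/0303378.

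[IS1] I. Itenberg and E. Shustin, Real enumerative invariants relative to the anti-canonical divisor and their refinement, arXiv:2303.06203.

[IS2] I. Itenberg and E. Shustin, Quantum index, Arnold–Rokhlin surfaces, and real enumerative geometry, arXiv:2607.21251.

[KR1] V. Kharlamov and R. Răsdeaconu, Counting real rational curves on K3 surfaces, *Int. Math. Res. Not.* (2015).

[KR2] V. Kharlamov and R. Răsdeaconu, Qualitative aspects of counting real rational curves on real K3 surfaces, *Geom. Topol.* 21 (2017).

[Lin] Y.-S. Lin, Reduced open Gromov–Witten invariants on K3 surfaces and multiple cover formula, preprint, 2016.

[Liu] C.-C. M. Liu, Moduli of $J$-holomorphic curves with Lagrangian boundary conditions and open Gromov–Witten invariants for an $S^1$-equivariant pair, arXiv:math/0210257.

[MS] D. McDuff and D. Salamon, *$J$-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

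[Mi] G. Mikhalkin, Quantum indices and refined enumeration of real plane curves, *Acta Math.* 219 (2017).

[P] B. Parker, Orientations for skein-valued curve counting, arXiv:2610.41233.

[Sh] E. Shustin, On higher genus Welschinger invariants of del Pezzo surfaces, *Int. Math. Res. Not.* (2015), 6907–6940.

[W1] J.-Y. Welschinger, Invariants of real symplectic 4-manifolds and lower bounds in real enumerative geometry, *Invent. Math.* 162 (2005).

[W2] J.-Y. Welschinger, Open Gromov–Witten invariants in dimension four, arXiv:1110.2705.
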